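\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\kk}{\mathbb K}
\newcommand{\OO}{\mathbb O}
\newcommand{\Aff}{\mathbb A}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\qq}{\mathfrak q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Hilb}{\mathbf{Hilb}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Mf}{\mathbf{Mf}}
\newcommand{\Lift}{\mathbf{L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

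\title[Singularities of the smoothable component]{Singularities of the smoothable component by marked bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use marked bases to determine the singularities of the smoothable components of Hilbert schemes of points. Up to smooth factors, they are exactly the reduced equidimensional singularities defined over the prime field, and an analogous statement holds over the integers. The proof identifies the smoothable component, near the Artinian reduction of a suitable set of points, with the spectrum of an extended Rees algebra. It follows that the smoothable component need not be normal, that it does not commute with reduction modulo a prime, and that the same singularities occur on secant varieties of Segre varieties.
\end{abstract}

\maketitle

\section*{Introduction}

The smoothable component of the Hilbert scheme of $d$ points in $\Aff^n$ is the closure of the locus of $d$ distinct points. It is smooth for $n\leq 2$ \cite{Fo}, it is always a blow-up of a symmetric product \cite{ES}, and its points correspond to the algebras of minimal border rank \cite{BL}. However, even its tangent spaces are usually out of reach (see \cite[Section 2.1]{J3}), and the description of its singularities is one of the problems collected in \cite{AIM}.

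Haiman conjectured that this component is always Cohen-Macaulay \cite[Section 5.2]{Ha}, and Lee disproved the conjecture for nine points in $\mathbb C^8$ \cite{Lee}. We know of no earlier example in which it fails to be normal. More is known about other loci. Following Vakil \cite{Va}, a moduli space satisfies Murphy's law if every singularity of finite type over $\mathbb Z$ appears on it, up to smooth factors. Erman proved this law for Hilbert function strata \cite{Er}, Jelisiejew proved it up to retraction for the Hilbert scheme of points of $\Aff^{16}$ \cite{J2}, and non-reduced points of the Gorenstein locus have recently been found in \cite{Os}. These results do not describe the smoothable component, which is reduced by definition. For instance, the points used in \cite{J2} have trivial negative tangents, so they do not lie on it.

We solve the problem when $n$ and $d$ are allowed to vary. Over any algebraically closed field, every singularity of a reduced equidimensional scheme of finite type over the prime field appears on a smoothable component, up to smooth factors. The same holds over $\mathbb Z$ for flat schemes (see Theorem \ref{th:main}). Since the smoothable component is itself such a scheme, no other singularity can appear.

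Our starting point is an idea of Bertone, Cioffi, Orth and Seiler \cite{BCOS}: a Cohen-Macaulay ideal and its Artinian reduction have marked bases over the same sous-escalier, and the second basis is obtained from the first by setting variables equal to zero. They use this fact to carry open conditions from the reduction back to the ideal. We apply it to a finite set of points $X$ and regard the reduction as a point of the same Hilbert scheme as $X$. The coefficients of the marked bases then compare a neighbourhood of the smooth point $X$ with a neighbourhood of a singular one.

After some preliminaries (see Section \ref{sec:prel}), we show that, if $X$ is essentially the only lifting of its Artinian reduction, then the smoothable component is locally the extended Rees algebra of the Hilbert function stratum of $X$ (see Theorem \ref{th:rees}). Our hypothesis is the small tangent space condition of \cite{IE,J1}, relaxed by one dimension. The relation between liftings and deformations of negative weight goes back to Pinkham \cite{Pi}; for liftings by marked bases, see \cite{BCGR}.

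Next we prove that the hypothesis can be forced by adding points to any set whose ideal is generated by quadrics (see Theorem \ref{th:lifting}). We then construct such sets with an arbitrarily singular stratum (see Theorem \ref{th:stratum}). Here we use the scheme-theoretic form of Mn\"ev's theorem \cite{Va,LV}, its translation into rank conditions on sparse matrices in the spirit of \cite{BB}, and self-associated sets of points (see \cite{EP}). An argument of the type of Tougeron's implicit function theorem \cite{To} concludes the proof. The last section also gives the applications to normality, to reduction modulo $p$ and to secant varieties (see Corollaries \ref{cor:normal}, \ref{cor:p} and \ref{cor:secant}).

\section{Preliminaries on singularity types and marked bases}\label{sec:prel}

Let $\kk$ be an algebraically closed field. Let $\OO$ be either $\kk$ or, if $\kk$ has positive characteristic, its ring of Witt vectors. The {\em prime ring} is the prime field of $\kk$ in the first case and $\mathbb Z$ in the second. Local rings are Noetherian $\OO$-algebras with residue field $\kk$.

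Two local rings have the same {\em type} if their completions become isomorphic after adjoining finitely many power series variables to each. Formally smooth local homomorphisms preserve the type. The type of a scheme at a $\kk$-point is the type of the local ring of its base change to $\OO$.

For a proper ideal $\qq$ of a ring $O$, the {\em extended Rees algebra} is
\[
\RR(O,\qq):=O[u,\qq/u]\subseteq O[u,u^{-1}].
\]
If $O$ is local, a {\em central point} is a $\kk$-point of $\Spec\RR(O,\qq)$ that lies over the closed point of $\Spec O$ and satisfies $u=0$. Completing $O$ changes neither the central points nor their completed local rings.

\begin{lemma}\label{lemma:types}
Let $\qq_1\subset O_1$ and $\qq_2\subset O_2$ be proper ideals of power series rings over $\OO$. If $O_1/\qq_1$ and $O_2/\qq_2$ have the same type, then the same types occur at the central points of $\RR(O_1,\qq_1)$ and of $\RR(O_2,\qq_2)$.
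\end{lemma}

\begin{proof}
Replacing $(O,\qq)$ by $(O[[z]],\qq O[[z]])$ or by $(O[[z]],(\qq,z))$ does not change the set of these types. Indeed, before completion the new algebras are the polynomial rings $\RR(O,\qq)[z]$ and $\RR(O,\qq)[z/u]$. By the first operation we can assume $O_1/\qq_1=O_2/\qq_2$. Let $\qq$ be the kernel of the surjection from $O_1\widehat\otimes_{\OO}O_2$ to this ring. Subtracting from each variable of $O_2$ an element of $O_1$ with the same image, we see that $(O_1\widehat\otimes_{\OO}O_2,\qq)$ is obtained from $(O_1,\qq_1)$ by repeating the second operation. By symmetry, it is also obtained in this way from $(O_2,\qq_2)$.
\end{proof}

We write $\Hilb^d_n$ for the Hilbert scheme of $d$ points of $\Aff^n_{\OO}$. The {\em smoothable component} $\Sm^d_n$ is the scheme-theoretic closure of the open set of \'etale subschemes. It is integral, flat over $\OO$ and defined over the prime ring.

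Let $J\subset R:=\kk[x_1,\dots,x_n]$ be a monomial ideal whose {\em sous-escalier} $\NN(J)$, that is, the set of terms outside $J$, has $d$ elements. The subschemes whose coordinate ring has basis $\NN(J)$ form an affine open subscheme $\Mf_J$ of $\Hilb^d_n$. The ideal of such a subscheme is generated by a unique {\em marked basis}
\[
x^\alpha-\sum_{x^\eta\in\NN(J)}C_{\alpha\eta}x^\eta ,
\]
where $x^\alpha$ runs over the terms of $J$ that are products of a variable and a term of $\NN(J)$. The $C_{\alpha\eta}$ generate the coordinate ring of $\Mf_J$ (see \cite{BC} and the references therein). We put no restriction on the degrees $|\eta|$. The {\em weight} of $C_{\alpha\eta}$ is $|\alpha|-|\eta|$, and the dilation $Z\mapsto uZ$ acts by
\begin{equation}\label{eq:weights}
C_{\alpha\eta}(uZ)=u^{|\alpha|-|\eta|}C_{\alpha\eta}(Z).
\end{equation}
At a homogeneous ideal $I\subset R$, the tangent space of $\Mf_J\otimes\kk$ is $\Hom_R(I,R/I)$. Its part of degree $-w$ is dual to the cotangent vectors of weight $w$.

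We describe a {\em set of points} by a finite set $X$ and a subspace $F\subseteq\kk^X$ that contains the function $x_0:=1$ and separates the elements of $X$. A basis $x_0,\dots,x_n$ of $F$ embeds $X$ in $\Aff^n_{\kk}$. Let $F^j\subseteq\kk^X$ be the span of the products of $j$ elements of $F$. The homogeneous coordinate ring of $X$ is $\bigoplus_jF^j=\Sym(F)/I(X)$, and its {\em Artinian reduction} is the quotient by $x_0$,
\[
A:=\textstyle\bigoplus_j F^j/F^{j-1}=R/I,\qquad I=I(X)/x_0I(X).
\]
We say that $X$ is {\em quadratic} if $I(X)$ is generated by quadrics. For $S\subseteq X$, we write $F(S)$ for the space of functions in $F$ with support in $S$. We denote by $\delta_p$ the characteristic function of $p\in X$, and we set $\langle\lambda,f\rangle:=\sum_p\lambda(p)f(p)$. We say that $\lambda$ {\em kills} $f$ if $\langle\lambda,f\rangle=0$.

Every $t\in F^*$ extends to a derivation of $\Sym(F)$. Its restriction $I(X)\to\Sym(F)/I(X)$ induces, modulo $x_0$, an element $\varphi_t\in\Hom_R(I,A)_{-1}$.

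\begin{definition}
The set $X$ is a {\em unique lifting} if $t\mapsto\varphi_t$ is an isomorphism from $F^*$ to $\Hom_R(I,A)_{<0}$.
\end{definition}

\section{Marked schemes and Rees algebras}\label{sec:rees}

In this section $X=\{p_1,\dots,p_d\}$ is a set of $d\geq2$ points with $F^3=\kk^X$. We choose coordinates such that $p_1=0$ and $x_1(p_2)=1$, and we let $J$ be an initial ideal of $I$. The terms of $\NN(J)$ of degree at most $j$ form a basis of $F^j$. Hence $\NN(J)$ contains all the variables and no term of degree higher than $3$. The only coefficients of negative weight are those with $|\alpha|=2$ and $|\eta|=3$, which have weight $-1$.

Both $X$ and $[A]:=\Spec A$ belong to $\Mf_J$. The coefficients of weight $-1$ vanish at $X$, and the marked basis of $A$ is obtained from that of $X$ by keeping only the coefficients of weight zero (compare \cite[Proposition 3.5]{BCOS}).

Let $\Lift\subseteq\Mf_J\otimes\kk$ be the {\em scheme of liftings} of $A$. It is defined by requiring that the coefficients of weight at most zero have the same values as at $[A]$. Equivalently, it parametrizes the ideals whose forms of highest degree generate $I$, so it is stable under translations. By \eqref{eq:weights}, the family $uX$ extends to $u=0$, where it gives $[A]$.

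\begin{lemma}\label{lemma:lift}
If $X$ is a unique lifting, then $(u,\tau)\mapsto uX+\tau$ is an isomorphism $\Aff^1\times\Aff^n\to\Lift$.
\end{lemma}

\begin{proof}
The ring of $\Lift$ is positively graded, and its tangent space at $[A]$ is $\Hom_R(I,A)_{<0}$. The morphism is equivariant. Its differential at the origin sends $(u,\tau)$ to $\varphi_t$, where $t(x_0)=u$ and $t(x_i)=-\tau_i$. So the ring of $\Lift$ is generated by $n+1$ elements of weight one, which map to a basis of the linear forms in $u,\tau$.
\end{proof}

Let $\Sigma$ be the smooth $\OO$-scheme of ordered $d$-tuples $X'=(p'_1,\dots,p'_d)$ of disjoint points such that $p'_1=0$, $x_1(p'_2)=1$ and $X'\in\Mf_J$. Let $O_\Sigma$ be its coordinate ring, and let $c_{\alpha\eta}\in O_\Sigma$ be the coefficients of the marked basis of $X'$. If necessary, we first shrink $\Sigma$ to an affine neighbourhood of $X$. The ideal
\[
\qq_X:=(c_{\alpha\eta} : |\alpha|=2,\ |\eta|=3)
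\]
defines the {\em Hilbert function stratum} of $X$. It is the locus where the polynomials of degree at most $2$ span, among the functions on $X'$, a direct summand of rank $\dim F^2$.

Set $B:=\RR(O_\Sigma,\qq_X)$. The elements $u^{|\alpha|-|\eta|}c_{\alpha\eta}$ belong to $B$. They satisfy the equations of $\Mf_J$, because they do so after inverting $u$. Composing with translations, we obtain a morphism
\[
\Phi:\Spec B\times\Aff^n\longrightarrow\Sm^d_n
\]
that extends $(X',u,\tau)\mapsto uX'+\tau$. It is equivariant when $u$ and $\tau$ have weight $1$ and $O_\Sigma$ has weight $0$.

\begin{theorem}\label{th:rees}
If $X$ is a unique lifting with $F^3=\kk^X$, then $\Phi$ is \'etale at $(b,0)$ for every central point $b$ of $\Spec B$ over $X$.
\end{theorem}

\begin{proof}
Let $o$ be the point over $X$ where $u$, $\tau$ and all the elements of weight $-1$ vanish, so that $\Phi(o)=[A]$. The \'etale locus is open and invariant, and $o$ lies in the closure of the orbit of $(b,0)$. Hence it is enough to prove that
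\[
\Phi^*:\widehat{\mathcal O}_{\Sm^d_n,[A]}\longrightarrow\widehat{\mathcal O}_{\Spec B\times\Aff^n,o}
\]
is bijective.

For surjectivity, we check that the differential of $\Phi\otimes\kk$ at $o$ is injective in each weight. The cotangent space at $o$ is spanned by $u$ and $\tau$, by elements of $O_\Sigma$, and by the elements $c_{\alpha\eta}/u$ of weight $-1$. The last ones are pull-backs of coordinates of $\Mf_J$. In the directions of $u$ and $\tau$, injectivity follows from Lemma \ref{lemma:lift}. A tangent vector of weight zero is a $\kk[\epsilon]$-point $X'$ of the stratum. If its image is zero, then $X'$ is a point of $\Lift$, so $X'=u'X+\tau'$ by Lemma \ref{lemma:lift}. The conditions on $p'_1$ and $p'_2$ give $\tau'=0$ and $u'=1$.

For injectivity, take $h\neq0$ in the source of $\Phi^*$. This ring is reduced, and the discriminant of the universal family is not a zero-divisor in it. So there are a complete discrete valuation ring $(D,\mm_D)$ with residue field $\kk$, and a $D$-point $Z$ centred at $[A]$, such that $h(Z)\neq0$ and the generic fibre of $Z$ is \'etale. It suffices to show that, after a finite extension of $D$, the point $Z$ lifts to a $D$-point centred at $o$.

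We can assume that the generic fibre of $Z$ consists of $d$ rational points. Their coordinates lie in $\mm_D$. Translating by an element of $\mm_D^n$, we can also assume that one of them is the origin. Some coefficient of $Z$ of positive weight is non-zero, since otherwise the variables would be nilpotent on $Z$. After extending $D$, choose $\varpi\in\mm_D$ such that $C_{\alpha\eta}(Z)/\varpi^{|\alpha|-|\eta|}$ belongs to $D$ for all coefficients of positive weight, and is a unit for at least one.

By \eqref{eq:weights}, $\varpi^{-1}Z$ is a $D$-point of $\Mf_J$. Its special fibre lies in $\Lift$, differs from $[A]$ and contains the origin. By Lemma \ref{lemma:lift} this fibre is $u_0X+\tau_0$. We have $u_0\neq0$, because the only translate of $[A]$ that contains the origin is $[A]$. Hence $\varpi^{-1}Z$ is \'etale over $D$, and we can write
\[
Z=uX'+\tau,\qquad u\in\mm_D,\quad \tau\in\mm_D^n,
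\]
where $X'\in\Sigma(D)$ is centred at $X$. The $D$-point $uX'=Z-\tau$ is centred at $[A]$, so its coefficients $c_{\alpha\eta}(X')/u$ of weight $-1$ belong to $\mm_D$. Thus $(X',u,\tau)$ is the required lift.
\end{proof}

\section{Lifting conditions by Gale vectors}\label{sec:gale}

We now enlarge a quadratic set to a unique lifting. The first lemma, in which $Y$ may be empty, will be used in the next section too.

\begin{lemma}\label{lemma:quadratic}
Let $X=Y\sqcup Y'$, let $1\in F\subseteq\kk^X$, and set $F_Y:=F|_Y$. Suppose that $Y'$ contains disjoint sets $G_1,\dots,G_4$ with the following property: for each $a$, every function whose restriction to $Y$ lies in $F_Y$ can be turned into an element of $F$ by changing its values on $G_a$. Then $F(Y')^2=\kk^{Y'}$ and $F^j=F_Y^j\oplus\kk^{Y'}$ for $j\geq2$. If $Y$ is quadratic or empty, then $X$ is quadratic.
\end{lemma}

\begin{proof}
For $p\in Y'\setminus G_a$, choose $y_{p,a}\in F$ that agrees with $\delta_p$ outside $G_a$. If $a\neq b$ and $p\notin G_a\cup G_b$, then $y_{p,a}y_{p,b}=\delta_p$ as functions. This proves the first assertion.

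Let $\Gamma:=\Sym(F)/(I(X)_2)$, and let $\varepsilon_p\in\Gamma_2=F^2$ be the element $\delta_p$. We claim that $x\varepsilon_p=0$ in $\Gamma$ if $x\in F$ and $x(p)=0$. Choose $c$ with $p\notin G_c$. Then $x$ is a combination of a function supported on $Y\cup G_c$ and of functions $y_{p',c}$ with $p'\neq p$. So we can assume $\supp x\subseteq Y\cup G_c\cup\{p'\}$. Choose $a\neq c$ with $p,p'\notin G_a$. The quadric $xy_{p,a}$ vanishes on $X$, and $\varepsilon_p$ is a multiple of $y_{p,a}$. The claim follows.

Hence, in degree $j\geq2$, the ideal $F(Y')\Gamma$ is spanned by the elements $x_0^{j-2}\varepsilon_p$. Every quadric vanishing on $Y$ can be corrected by the $\varepsilon_p$ so that it vanishes on $X$. So the quotient of $\Gamma$ by this ideal is $\Sym(F_Y)/(I(Y)_2)$. If $Y$ is quadratic or empty, we obtain $\dim\Gamma_j\leq|Y'|+\dim F_Y^j=\dim F^j$.
\end{proof}

Let $(Y,F_Y)$ be a quadratic set and put $r:=|Y|+4$. Let $\ell_1,\dots,\ell_r$ be the coordinates of $\kk^r$, and let $\Pi_i$ be the space of forms of degree $i$ in them. Consider on $\kk^r\times\kk^r$ the forms
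\[
D_1(g,g'):=\ell_1(g)\ell_2(g')-\ell_2(g)\ell_1(g'),\qquad
D_2(g,g'):=\ell_3(g)\ell_4(g')-\ell_4(g)\ell_3(g').
\]
Set $N_0:=\dim(\Pi_2\otimes\Pi_3)$, and let $Y'$ be a set with $(r+3)N_0$ elements. We call a subset of $Y'$ {\em large} if it has exactly $N_0$ elements.

We attach a {\em Gale vector} $g_p\in\kk^r$ to every $p\in X:=Y\sqcup Y'$. To the points of $Y$ we attach the last $|Y|$ vectors of the standard basis. To the points of $Y'$ we attach general vectors subject to $\sum_{p\in X}g_p=0$. Then the following properties hold.
\begin{itemize}
\item[(a)] Any $r$ Gale vectors of $Y'$ are independent. For distinct $p,q\in Y'$, none of $\ell_1(g_p)$, $D_1(g_p,g_q)$, $D_2(g_p,g_q)$ is zero.
\item[(b)] No non-zero form of degree at most $3$ vanishes at all the Gale vectors of a large set.
\item[(c)] If $S$ is large and $h\in\Pi_2\otimes\Pi_3$ satisfies $h(\cdot,g_q)\in(D_1(\cdot,g_q),D_2(\cdot,g_q))$ for all $q\in S$, then $h\in(D_1,D_2)$.
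\end{itemize}
Indeed, each condition involves fewer than $|Y'|$ vectors, so the linear constraint is irrelevant. For (c), note that $(D_1,D_2)$ is a prime ideal. A form $h$ outside it therefore fails the condition at a general vector. So every new general vector reduces the space of solutions, until only the elements of $(D_1,D_2)$ are left.

We define
\begin{equation}\label{eq:F}
F:=\Bigl\{x\in\kk^X : x|_Y\in F_Y,\ \sum_{p\in X}x(p)g_p=0\Bigr\}.
\end{equation}
This space contains $1$, and Lemma \ref{lemma:quadratic} applies with any four disjoint $r$-subsets of $Y'$. By the choice of the Gale vectors of $Y$, an element of $F$ that vanishes on $Y'$ is zero. We regard forms on $\kk^r$ as functions on $X$. Then $\ell_1,\dots,\ell_4$ kill $F$ and vanish on $Y$.

\begin{lemma}\label{lemma:constant}
Let $S_1,S_2$ be disjoint large sets.
\begin{itemize}
\item[(i)] If $f\in\kk^{S_1}$ satisfies $\langle\ell_i,zf\rangle=0$ for all $z\in F(S_1)$ and $i=1,2$, then $f$ is constant.
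\item[(ii)] Let $a:F(S_2)\to\kk^{S_1}$ and $b:F(S_1)\to\kk^{S_2}$ be linear maps such that $\langle\ell_i,z\,a(y)\rangle=\langle\ell_i,y\,b(z)\rangle$ for all $z\in F(S_1)$, $y\in F(S_2)$ and $i\leq4$. Then every $a(y)$ is a constant function.
\end{itemize}
\end{lemma}

\begin{proof}
The annihilator of $F(S_k)$ in $\kk^{S_k}$ is $\Pi_1$. In (i) we thus have $\ell_if=\mu_i$ with $\mu_i\in\Pi_1$. By (b), $\ell_2\mu_1=\ell_1\mu_2$ as polynomials. So $\mu_1$ is a scalar multiple of $\ell_1$, and $f$ is constant.

For (ii), choose functions $M,M'$ on $S_1\times S_2$ such that
\[
a(y)(p)=\sum_qM(p,q)y(q),\qquad b(z)(q)=\sum_pM'(p,q)z(p).
\]
The hypothesis says that $\ell_i(p)M-\ell_i(q)M'$ belongs to $\Pi_1\otimes\kk^{S_2}+\kk^{S_1}\otimes\Pi_1$. Eliminating $M'$, we obtain
\[
D_kM=\alpha_k+\beta_k,\qquad \alpha_k\in\Pi_1\otimes\kk^{S_2},\quad\beta_k\in\kk^{S_1}\otimes\Pi_2,\qquad k=1,2.
\]
The function $h:=D_2\alpha_1-D_1\alpha_2=D_1\beta_2-D_2\beta_1$ belongs to
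\[
(\Pi_2\otimes\kk^{S_2})\cap(\kk^{S_1}\otimes\Pi_3)=\Pi_2\otimes\Pi_3 .
\]
By (b) and (c), $h=D_2\gamma_1-D_1\gamma_2$ with $\gamma_k\in\Pi_1\otimes\Pi_2$. Replacing $\alpha_k$ by $\alpha_k-\gamma_k$ and $\beta_k$ by $\beta_k+\gamma_k$, we can assume $h=0$.

When one argument is fixed, $D_1$ and $D_2$ become independent linear forms. By (b) and unique factorization, $\alpha_1=D_1c$ and $\beta_1=D_1e$, where $c$ depends only on $q$ and $e\in\kk^{S_1}\otimes\Pi_1$. By (a) we get $M=c+e$. Hence $a(y)(p)=\langle c,y\rangle$ for every $p$.
\end{proof}

\begin{theorem}\label{th:lifting}
The set $(X,F)$ defined by \eqref{eq:F} is quadratic and is a unique lifting.
\end{theorem}

\begin{proof}
The set is quadratic by Lemma \ref{lemma:quadratic}. So a homomorphism $I\to A$ is determined by its values on $Q:=I(X)_2\cong I_2$.

By (a), every $(r+1)$-subset of $Y'$ is the support of a function in $F$, unique up to a scalar. We call such a function a {\em circuit}. We call $x\in F$ {\em elementary} if $\supp x$ meets $Y'$ in at most $r+1$ points. If $G\subset Y'$ has $r$ elements, then $F$ has a basis made of functions supported on $Y\cup G$ and of circuits supported on the sets $G\cup\{p\}$. Two functions are {\em disjoint} if their supports are. The size of $Y'$ leaves room for all the choices below.

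Let $\varphi:Q\to A_1=F/\kk$ come from a homomorphism of degree $-1$. A relation $\sum z_kq_k=0$ in $\Sym^3F$, with $z_k\in F$ and $q_k\in Q$, gives $\sum z_k\varphi(q_k)\in F$. Hence
\begin{equation}\label{eq:syz}
\textstyle\sum_k\langle\ell_i,z_k\varphi(q_k)\rangle=0,\qquad i\leq4 .
\end{equation}

{\em Step 1.} Let $x$ be elementary, and let $S_1,S_2$ be disjoint large sets that avoid $\supp x$. Apply \eqref{eq:syz} to the relation $z(xy)=y(xz)$, for $z\in F(S_1)$ and $y\in F(S_2)$. By Lemma \ref{lemma:constant}(ii), $\varphi(xy)$ is constant on $S_1$. So, if $y$ is a circuit disjoint from $x$, the class $\varphi(xy)$ has a representative $m(x,y)=m(y,x)\in F$ that vanishes on $Y'\setminus(\supp x\cup\supp y)$.

{\em Step 2.} Let $w,x$ be disjoint elementary functions, one of which is a circuit, and let $p\in Y'\cap\supp x$. Choose a circuit $z$ disjoint from $w$ whose support meets $\supp x$ exactly in $p$. Apply \eqref{eq:syz} to $z(wx)=x(wz)$ with $i=1$. By Step 1 only the point $p$ contributes, and we get
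\[
m(w,x)(p)/x(p)=m(w,z)(p)/z(p).
\]
The same $z$ can be used for two choices of $x$, so this ratio depends only on $w$ and $p$. We denote it by $t_w(p)$. Thus, for an elementary $x$ and a circuit $y$ disjoint from it,
\begin{equation}\label{eq:m}
m(x,y)=t_x\,y+t_y\,x\quad\text{on }Y' .
\end{equation}

{\em Step 3.} Let $S_1,S_2$ be disjoint large sets, and choose bases of $F(S_1)$ and $F(S_2)$ made of circuits. On these bases define $a(y):=t_y|_{S_1}$ and $b(x):=-t_x|_{S_2}$. Since $\ell_i$ kills $m(x,y)$, formula \eqref{eq:m} shows that Lemma \ref{lemma:constant}(ii) applies. Varying the sets and the bases, we find that $t_y$ is a constant $t(y)$ for every circuit $y$.

For an arbitrary elementary $x$, formula \eqref{eq:m} now gives $\langle\ell_i,t_xy\rangle=0$ for all circuits $y$ disjoint from $x$. By Lemma \ref{lemma:constant}(i), $t_x$ is a constant $t(x)$ too. Since elements of $F$ are determined by their values on $Y'$, we obtain
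\[
\varphi(xy)=t(x)y+t(y)x\quad\text{in }F/\kk .
\]
Expand $x$ in the basis associated with a fixed set $G$, and choose $y$ disjoint from $x$ and from all the basis elements involved. As $\varphi(xy)$ is linear in $x$, it follows that $t$ is the restriction of a linear form $t\in F^*$. Subtracting $\varphi_t$, we can assume that $\varphi$ vanishes on the span $\mathcal D\subseteq Q$ of all products $xy$ with $x$ elementary and $y$ a circuit disjoint from $x$.

{\em Step 4.} Let $S$ be large and set $F':=F(X\setminus S)$. The space $F'$ is spanned by elementary functions and $F(S)$ is spanned by circuits, so $F'\cdot F(S)\subseteq\mathcal D$. If $q\in Q\cap\Sym^2F'$ and $z\in F(S)$, then $zq$ belongs to $F\cdot\mathcal D$. By \eqref{eq:syz} and Lemma \ref{lemma:constant}(i), $\varphi(q)$ is constant on $S$.

We claim that $Q\subseteq\mathcal D+\Sym^2F'$. Choose pairwise disjoint circuits $y_p$, for $p\in S$, with $S\cap\supp y_p=\{p\}$. They span a complement of $F'$ in $F$, and $y_py_{p'}\in\mathcal D$ for $p\neq p'$. Given an elementary $x\in F'$, choose a circuit $y$ disjoint from $x$ with $y|_S=y_p|_S$. Then
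\[
y_px=yx+(y_p-y)x\in\mathcal D+\Sym^2F' .
\]
So every quadric is congruent modulo $\mathcal D+\Sym^2F'$ to some $\sum c_py_p^2$. If the quadric vanishes on $S$, then all the $c_p$ are zero. This proves the claim.

Hence, for every $q\in Q$, the function $\varphi(q)$ is constant on every large set. It is therefore constant on $Y'$, and so on $X$. Thus $\varphi=0$.

{\em Step 5.} If $t\neq0$, choose an elementary $x$ with $t(x)\neq0$ and circuits $y,y'$ such that $x,y,y'$ are pairwise disjoint. Then $\varphi_t(xy)$ and $\varphi_t(xy')$ are independent in $F/\kk$. So $t\mapsto\varphi_t$ is injective, and no $\varphi_t$ has rank one on $Q$. A non-zero homomorphism of degree $-2$, multiplied by a non-zero element of $A_1$, would have degree $-1$ and rank one on $Q$. Hence there is none. Homomorphisms of lower degree vanish on $Q$.
\end{proof}

\section{Hilbert function conditions by incidence schemes}\label{sec:mnev}

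We use Mn\"ev's theorem in the following form.

\begin{theorem}\cite[Section 3]{Va}, \cite[Theorem 1.1]{LV}\label{th:mnev}
Let $W$ be a scheme of finite type over $\mathbb Z$ and let $P\in W(\kk)$. There are non-zero vectors $s_1,\dots,s_m\in\kk^3$ and a set of triples of indices with the following properties. The vectors of each triple are dependent but pairwise independent. The subscheme $\mathbf M\subseteq(\Aff^3)^m$ defined by the determinants of the triples has at $(s_1,\dots,s_m)$ the type of $W$ at $P$.
\end{theorem}

The cited theorem concerns incidence schemes of distinct points and lines in $\mathbb P^2$, with four points fixed and at least three points on each line. To obtain our form, we determine each line by two of its points, release the four fixed points and lift points to vectors. None of these steps changes the type.

We add three general vectors, which multiplies $\mathbf M$ by an affine space, and we keep the letter $m$ for the total number of vectors. We call {\em distinguished} the given triples, and also the quadruples made of one old index and the three new ones. The vectors of a distinguished set satisfy a unique linear relation up to scalars, and all its coefficients are non-zero. These relations span all the linear relations among $s_1,\dots,s_m$.

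Choose $N\geq10$ so large that six elements of $\{1,\dots,N\}$ can be reserved for each distinguished set, with no element reserved twice. Put
\[
\Theta:=\{1,\dots,m\}\times\{1,\dots,N\},\qquad s_{(i,a)}:=s_i .
\]
Let $Y_0$ be the collection of the following subsets of $\Theta$:
\begin{itemize}
\item the pairs $\{(i,a),(i,b)\}$ with $a\neq b$;
\item the sets $K\times\{a\}$, where $K$ is distinguished and $a$ is reserved for $K$.
\end{itemize}
For $j\in\Theta$ set $S_j:=\{e\in Y_0 : j\in e\}$. By construction, $|S_j\cap S_l|\leq1$ for $j\neq l$.

For every $e\in Y_0$ choose a relation $\sum_{j\in e}\rho_j(e)s_j=0$ with non-zero coefficients. This defines functions $\rho_j\in\kk^{Y_0}$ with support $S_j$, and a linear map
\[
\rho:\kk^\Theta\to\kk^{Y_0},\qquad\sigma\mapsto\textstyle\sum_j\sigma_j\rho_j .
\]
Its kernel is the three-dimensional space of vectors $(\psi(s_j))_j$, where $\psi$ is a linear form on $\kk^3$. Let $F_0\subseteq\kk^{Y_0}$ be the annihilator of all the $\rho_j$.

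\begin{lemma}\label{lemma:Y0}
The chosen relations can be rescaled so that $1\in F_0$. Then:
\begin{itemize}
\item[(i)] $(Y_0,F_0)$ is quadratic and $F_0^2=\kk^{Y_0}$;
\item[(ii)] $F_0(Y_0\setminus S_j)^2=\kk^{Y_0\setminus S_j}$ for every $j$;
\item[(iii)] for all $j,l$, possibly equal, $F_0|_{S_j\cup S_l}$ is the annihilator of $\rho_j$ and $\rho_l$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta'\subset\Theta$ have at most two elements. For every $i$, the pairs $\{(i,a),(i,b)\}$ that avoid $\Theta'$ form a complete graph on at least eight vertices. This graph has four edge-disjoint spanning trees. For every distinguished $K$, at least four of the sets $K\times\{a\}$ avoid $\Theta'$. Taking one tree for each $i$ and one set for each $K$, we obtain four disjoint subsets $G$ of $Y_0\setminus\bigcup_{j\in\Theta'}S_j$ with the following property: if $\rho(\sigma)$ vanishes on $G$, then $\sigma$ agrees outside $\Theta'$ with an element of $\ker\rho$.

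With $\Theta'=\{j,l\}$, this shows that an element of the image of $\rho$ supported on $S_j\cup S_l$ is a combination of $\rho_j$ and $\rho_l$, which is (iii). In general, by duality, every function that vanishes on $\bigcup_{j\in\Theta'}S_j$ can be turned into an element of $F_0$ by changing its values on $G$. With $\Theta'=\{j\}$, correcting $\delta_e$ on two sets $G$ that avoid $e$ gives (ii).

With $\Theta'=\emptyset$, we see that $F_0$ has no base point. So it contains a nowhere vanishing function $f$. Multiplying the relation of each $e$ by $f(e)$, we obtain $1\in F_0$. Then (i) follows from Lemma \ref{lemma:quadratic}.
\end{proof}

Let $S_j^+$ be a new copy of $S_j$, and let $\chi_j$ be its characteristic function. We set
\[
Y:=Y_0\sqcup\bigsqcup_{j\in\Theta}S_j^+,\qquad F_Y:=\pi^*F_0\oplus\bigoplus_{j\in\Theta}\kk\chi_j,
\]
where $\pi:Y\to Y_0$ is the natural projection. The {\em block} $B_j$ is $S_j\cup S_j^+$. Let $\lambda_j$ be the function supported on $B_j$ that equals $\rho_j$ on $S_j$ and $-\rho_j$ on $S_j^+$. Finally, let $H_j:=F_0|_{S_j}$, which is the annihilator of $\rho_j$.

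By Lemma \ref{lemma:Y0}(i), we have $F_Y^2=\pi^*\kk^{Y_0}\oplus\bigoplus_j\chi_jH_j$ and $F_Y^3=\kk^Y$. Hence the $\lambda_j$ form a basis of the annihilator of $F_Y^2$. Moreover, $Y$ is quadratic. To see this, consider the quadrics of $Y_0$ together with
\[
\chi_j\chi_l\quad(j\neq l),\qquad\chi_j(\chi_j-x_0),\qquad\chi_jf\quad(f\in F_0(Y_0\setminus S_j)).
\]
By Lemma \ref{lemma:Y0}(i) and (ii), the quotient by these quadrics is the direct sum of the ring of $Y_0$ and of shifted copies of the rings of the sets $S_j$. This is the ring of $Y$.

From now on, $(X,F)$ is the set obtained from $(Y,F_Y)$ by \eqref{eq:F}. It is a unique lifting by Theorem \ref{th:lifting}. By Lemma \ref{lemma:quadratic}, $F^3=\kk^X$, and the $\lambda_j$ form a basis of the annihilator of $F^2$. The space $F|_{B_j}$ has dimension $|S_j|=|B_j|/2$ and is isotropic for the form $\langle\lambda_j,yz\rangle$, so each block is self-associated. We fix a point $q_j\in S_j^+$ for every $j$.

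\begin{lemma}\label{lemma:separate}
If $\mu\in\kk^{X\setminus B_j}$ kills $F(X\setminus B_j)^2$ and vanishes at $q_l$ for all $l\neq j$, then $\mu=0$.
\end{lemma}

\begin{proof}
Since $F(Y')^2=\kk^{Y'}$, the function $\mu$ is supported on $Y$. Let $l\neq j$. Then $\mu$ kills $\chi_l^2$ and the products $\chi_l\pi^*f$ with $f\in F_0(Y_0\setminus S_j)$. By Lemma \ref{lemma:Y0}(iii), these $f$ restrict to all the elements of $H_l$ that vanish on $S_j\cap S_l$. As this intersection has at most one point, they span $H_l$ together with $1$. So $\mu|_{S_l^+}$ is a multiple of $\rho_l$, and it is zero because $\mu(q_l)=0$. Hence $\mu$ is supported on $Y_0\setminus S_j$, and we conclude by Lemma \ref{lemma:Y0}(ii).
\end{proof}

\begin{theorem}\label{th:stratum}
The Hilbert function stratum of $X$ has at $X$ the type of $\mathbf M$ at $(s_1,\dots,s_m)$.
\end{theorem}

\begin{proof}
We regard the points of $X$ as vectors of $\kk^{n+1}$, by means of $x_0,\dots,x_n$. Let $(T,\mm)$ be an Artinian local ring. A lift of these vectors to $T^{n+1}$ gives $n+1$ functions, which span a direct summand $F_T\subseteq T^X$. Let $\mathcal S(T)$ be the set of lifts for which every $\lambda_j$ lifts to some $\lambda'_j\in T^X$ that kills $F_T^2$. Equivalently, $F_T^2$ is a direct summand of rank $\dim F^2$. Dividing each vector by its first coordinate, and normalizing by a translation and a dilation, we obtain a formally smooth map from $\mathcal S$ to the formal neighbourhood of $X$ in its stratum. So it suffices to compare $\mathcal S$ with $\mathbf M$.

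{\em Step 1: each quadratic relation stays on its block.} Take an element of $\mathcal S(T)$. The $\lambda'_j$ form a basis of the annihilator of $F_T^2$, and we can choose them so that $\lambda'_j(q_l)=0$ for $l\neq j$. Fix $j$, and let $\mathfrak a\subseteq\mm$ be the ideal generated by the values of $\lambda'_j$ outside $B_j$.

Choose $B^0\subset B_j$ such that the restriction $F|_{B_j}\to\kk^{B^0}$ is bijective. By isotropy, an element of $F|_{B_j}$ supported on $B^0$ is zero. Hence the restriction to $B_j\setminus B^0$ is bijective too. Every $y\in F(X\setminus B_j)$ has a lift $y'\in F_T$ that vanishes on $B^0$. Use $\langle\lambda'_j,y'z\rangle=0$, where $z\in F_T$ restricts to $\delta_p$ on $B_j\setminus B^0$. It shows that all the values of $y'$ on $B_j$ lie in $\mathfrak a$.

For two such lifts $y',z'$ we then have
\[
\sum_{p\notin B_j}\lambda'_j(p)y'(p)z'(p)\in\mathfrak a^2\subseteq\mm\mathfrak a .
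\]
Apply Lemma \ref{lemma:separate} to the class of $\lambda'_j|_{X\setminus B_j}$ in $\kk^{X\setminus B_j}\otimes\mathfrak a/\mm\mathfrak a$. We get $\mathfrak a=\mm\mathfrak a$, so $\mathfrak a=0$. Thus $\lambda'_j$ is supported on $B_j$, and this determines it up to a unit. Moreover, the lifts $y'$ vanish on $B_j$, so $F_T|_{B_j}$ is a direct summand of rank $|S_j|$.

{\em Step 2: the linear relations lift.} Let $E_j\subseteq T^{B_j}$ be the annihilator of $F_T|_{B_j}$, and consider the sum map $\bigoplus_jE_j\to T^Y$. A function on $Y$ belongs to $F_Y$ if and only if its restriction to every block $B_j$ belongs to $F|_{B_j}$. So, modulo $\mm$, the image of the sum map is the annihilator of $F_Y$. On the other hand, the image kills $F_T|_Y$, which contains a direct summand of rank $\dim F_Y$. Hence the sum map has constant rank, and its kernel surjects onto the kernel of its reduction.

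The set $S_j^+$ meets no other block. So the $j$-th component of an element of the kernel is supported on $S_j$. Modulo $\mm$, the kernel therefore consists of the vectors $(\sigma_j\rho_j)_j$ with $\sigma\in\ker\rho$. For every $j$ some such $\sigma$ has $\sigma_j\neq0$. Hence $\rho_j$ lifts to some $\rho'_j\in T^{S_j}$ that kills $F_T$. Since $F|_{S_j}$ is a hyperplane, every element of $T^{S_j}$ that kills $F_T$ is a multiple of $\rho'_j$.

It follows that the kernel of the corresponding map $\rho':T^\Theta\to T^{Y_0}$ surjects onto $\ker\rho$. So it is a direct summand of rank three. Choosing a basis of it, we obtain lifts $s'_j\in T^3$ of the vectors $s_j$ such that
\begin{equation}\label{eq:stress}
\textstyle\sum_{j\in e}\rho'_j(e)s'_j=0\qquad\text{for every }e\in Y_0 .
\end{equation}

{\em Step 3: comparison with $\mathbf M$.} Let $\mathcal W(T)$ be the set of elements of $\mathcal S(T)$ together with choices of $\lambda'_j\in T^{B_j}$, $\rho'_j\in T^{S_j}$ and $s'_j\in T^3$ as above. These choices exist and are unique up to units and the action of $\GL_3$. Hence $\mathcal W\to\mathcal S$ is formally smooth. By \eqref{eq:stress}, each $s'_{(i,a)}$ is a unit multiple of $s'_{(i,1)}$, and $(s'_{(i,1)})_i$ is a point of $\mathbf M$. We show that the resulting map $\mathcal W\to\mathbf M$ is formally smooth too.

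Let $T''\to T$ be a small extension. Take an element of $\mathcal W(T)$ and a lift of its image to $\mathbf M(T'')$. Lifting the units, we obtain vectors $s''_j$ for all $j\in\Theta$. For every $e$, the vectors $s''_j$ with $j\in e$ span a direct summand of rank $|e|-1$. So the relation \eqref{eq:stress} lifts, and we obtain functions $\rho''_j$.

The map $\rho''$ has constant rank, because its kernel contains a direct summand of rank three. Hence the $n+1$ coordinate functions on $Y_0$ lift to functions killed by all the $\rho''_j$. This lifts the vectors of $Y_0$. We lift the vectors of $Y'$ arbitrarily.

It remains to lift the vectors of $S_j^+$ and the function $\lambda'_j$, separately for each $j$. The lifted vectors of $S_j$ span a direct summand of rank $|S_j|-1$. By Step 1, the vectors of $B_j$ span over $T$ a direct summand of rank $|S_j|$. We lift the latter to a direct summand $L''$ that contains the former. We must now lift the vectors of $S_j^+$ inside $L''$, together with $\lambda'_j$, so that
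\[
\textstyle\sum_{p\in B_j}\lambda''_j(p)\,p''\otimes p''=0 .
\]
Let $L\subseteq\kk^{n+1}$ be the span of $B_j$. It suffices that the linearization of this equation be surjective onto the symmetric tensors in $L\otimes L$.

Suppose that a quadratic form on $L$ annihilates the image of the linearization. Then it vanishes on $B_j$, and every $p\in S_j^+$ lies in the kernel of its polar form. These vectors span the hyperplane $x_0=\chi_j$ of $L$. So the form is a multiple of $(x_0-\chi_j)^2$. As it vanishes on $S_j$, it is zero. This concludes the proof.
\end{proof}

\section{Construction of singularities inside the smoothable component}\label{sec:main}

It remains to see which singularities extended Rees algebras can have. In this section, $V$ is a reduced scheme that is flat and of finite type over the prime ring, and whose irreducible components all have the same dimension.

\begin{lemma}\label{lemma:tougeron}
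Suppose that $V$ is not smooth at $P\in V(\kk)$, and embed an affine neighbourhood of $P$ in $\Aff^N$. Let $O$ be the completed local ring of $\Aff^N_{\OO}$ at $P$. There is a proper ideal $\qq\subset O$, generated by polynomials over the prime ring, such that the type of $V$ at $P$ occurs at a central point of $\RR(O,\qq)$.
\end{lemma}

\begin{proof}
Let $\mathfrak c$ be the ideal of the neighbourhood and let $c$ be its codimension. Choose $f=(f_1,\dots,f_c)$ in $\mathfrak c$ generating $\mathfrak c$ at all its minimal primes. Since $V$ is generically smooth, the Jacobian matrix $\partial f$ has rank $c$ at these primes. Consider the product of $((f):\mathfrak c)$ and of the ideal of maximal minors of $\partial f$. By prime avoidance, it contains an element $\Delta$ outside all the minimal primes of $\mathfrak c$. Then
\[
\mathfrak c=((f):\Delta^\infty),\qquad\partial f\cdot M=\Delta\cdot\mathrm{Id}_c
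\]
for some $N\times c$ matrix of polynomials $M$. Moreover, $\Delta(P)=0$, because $V$ is not smooth at $P$.

Let $w=(w_1,\dots,w_c)$ be new variables. By Taylor's formula,
\[
f(x+\Delta^2M\eta)=f(x)+\Delta^3\bigl(\eta+\Delta\,\Xi(\eta)\bigr),
\]
where the entries of $\Xi(\eta)$ lie in $(\eta_1,\dots,\eta_c)^2$. The equation $\eta+\Delta\,\Xi(\eta)=-w$ has a solution with entries in $(w)O[[w]]$. The substitution $x\mapsto x+\Delta^2M\eta$ is then an automorphism of $O[[w]]$. It sends $f$ to $f-\Delta^3w$, and $\Delta$ to a unit multiple of $\Delta$. Hence
\[
(O/\mathfrak cO)[[w]]\;\cong\;O[[w]]\big/\bigl((f-\Delta^3w):\Delta^\infty\bigr).
\]
The right-hand side is the completion of $O[f/\Delta^3]$ at the point over $P$ where $f/\Delta^3=0$.

Set $\qq:=(f,\Delta^3)$ and $e:=\Delta^3/u$. Then $\RR(O,\qq)[e^{-1}]=O[f/\Delta^3][e,e^{-1}]$. The point where $f/\Delta^3=0$ and $e=1$ is the required central point.
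\end{proof}

\begin{theorem}\label{th:main}
For every $V$ as above and every $P\in V(\kk)$, there are integers $n,d$ and a $\kk$-point of $\Sm^d_n$ at which $\Sm^d_n$ has the type of $V$ at $P$. Conversely, every type that occurs on some $\Sm^d_n$ arises from such a pair $(V,P)$.
\end{theorem}

\begin{proof}
For the converse, we take as $V$ the smoothable component over the prime ring. For the first assertion, we can assume that $V$ is not smooth at $P$, since a reduced subscheme is a smooth point of $\Sm^d_n$.

Take $O$ and $\qq$ as in Lemma \ref{lemma:tougeron}. Clearing denominators if necessary, we see that $O/\qq$ is the completed local ring at $P$ of a scheme $W$ of finite type over $\mathbb Z$, after base change to $\OO$. By Theorems \ref{th:mnev} and \ref{th:stratum}, there is a set of points $X$ whose Hilbert function stratum has the type of $O/\qq$. This set satisfies $F^3=\kk^X$ and is a unique lifting by Theorem \ref{th:lifting}.

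By Lemma \ref{lemma:types}, the type of $V$ at $P$ occurs at a central point $b$ of $\RR(O_\Sigma,\qq_X)$ over $X$. By Theorem \ref{th:rees}, it is the type of $\Sm^d_n$ at $\Phi(b,0)$.
\end{proof}

\begin{corollary}\label{cor:normal}
Over every algebraically closed field, there are smoothable components that are not normal. There is no bound on the number of analytic branches of a smoothable component at a point, nor on the difference between the dimension and the depth of its local rings.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:main} to the union of $k$ coordinate axes, and to two $k$-dimensional linear spaces that meet in one point.
\end{proof}

\begin{corollary}\label{cor:p}
For every prime $p$ there is a finite $\overline{\mathbb F}_p$-algebra that is not smoothable, but is the special fibre of a finite flat algebra with \'etale generic fibre over a discrete valuation ring of characteristic zero.
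\end{corollary}

\begin{proof}
Let $\OO$ be the ring of Witt vectors of $\kk=\overline{\mathbb F}_p$, and apply Theorem \ref{th:main} to $V=\Spec\mathbb Z[x]/(x^2-p)$. At the resulting point $Z$, the scheme $\Sm^d_n\otimes\kk$ has the type of $\kk[x]/(x^2)$. So it is generically non-reduced along every component through $Z$. The smoothable component over $\kk$ is a generically reduced component of this scheme, hence it does not contain $Z$. On the other hand, $p$ and the discriminant are not zero-divisors on $\Sm^d_n$. So some point of $\Sm^d_n$ with values in a discrete valuation ring is centred at $Z$ and makes neither of them vanish.
\end{proof}

For the last application we take $\OO=\kk$. Let $\sigma_d\subseteq\Hom(\kk^d\otimes\kk^d,\kk^d)$ be the affine cone over the $d$-th secant variety of $\mathbb P^{d-1}\times\mathbb P^{d-1}\times\mathbb P^{d-1}$. It is the closure of the $\GL_d^3$-orbit of the multiplication of the algebra $\kk^d$. It is known that $\sigma_d$ is not normal in general \cite{BI}. The link with smoothable algebras used below is due to Bl\"aser and Lysikov \cite{BL}.

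\begin{corollary}\label{cor:secant}
Every singularity type of a reduced equidimensional scheme of finite type over the prime field occurs on some $\sigma_d$.
\end{corollary}

\begin{proof}
Fix a non-zero vector $e\in\kk^d$. Let $\mathcal U$ be the open set of bilinear maps $\beta$ for which $\beta_1:=\beta(e,\cdot)$ and $\beta_2:=\beta(\cdot,e)$ are invertible. Then $g:=\beta_2^{-1}\beta_1$ fixes $e$, and $(x,y)\mapsto\beta_1^{-1}\beta(gx,y)$ is a product with unit $e$. This identifies $\mathcal U$ with the product of $\GL_d$, the stabilizer of $e$, and the space of products with unit $e$.

A unital product in the orbit of $\kk^d$ has the form $h(c\cdot h^{-1}x\cdot h^{-1}y)$, with $h\in\GL_d$ and $c\in\kk^d$ invertible. So it defines an algebra isomorphic to $\kk^d$. Therefore $\sigma_d\cap\mathcal U$ is the product of a smooth variety and of the closure of the \'etale algebras among the algebra structures with unit $e$.

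The scheme of such commutative algebra structures, together with $n$ generators, is smooth over the scheme of algebra structures. It is also smooth and surjective over $\Hilb^d_n$ (compare \cite[Section 4]{Po}). Both morphisms respect the \'etale loci, and hence their closures. So every type on $\Sm^d_n$ occurs on $\sigma_d$.
\end{proof}

\begin{example}
To obtain a non-normal point, Lemma \ref{lemma:tougeron} is not needed. Apply Theorem \ref{th:mnev} to $W=\Spec\mathbb Z[a,b]/(a^2,b^2)$, and let $X$ be the set constructed in Section \ref{sec:mnev}. By Lemma \ref{lemma:types} and Theorem \ref{th:rees}, near the Artinian reduction of $X$ the smoothable component has the singularities of the blow-up of the plane along $(a^2,b^2)$. One chart of this blow-up is the Whitney umbrella $a^2=wb^2$.
\end{example}

\begin{remark}
At the singular points that we construct, all the coefficients of positive weight vanish. So they correspond to local algebras whose maximal ideal has zero fourth power. Their embedding dimension depends on $V$. Our method does not decide whether Theorem \ref{th:main} holds for a fixed $n$, or on the Gorenstein locus. In particular, it does not decide whether the smoothable components of $\Aff^3$ are normal.
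\end{remark}

\end{document}
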